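# Differential equations driven by non-commutative fractional Brownian motion, and strong convergence of their matrix models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that equations such as $dY=f(Y)\,dX\,g(Y)$, driven by free or $q$-deformed fractional Brownian motion, are well posed in operator norm for every Hurst index $H>1/4$. This range is optimal. The same estimates hold for equations driven by $N\times N$ Hermitian fractional Brownian motion, with constants independent of $N$. Consequently the matrix solutions converge strongly to the free solution, and in particular have no outlier eigenvalues. For $H<1/4$ we show that, after rescaling the mollified noise, the free solutions converge in distribution to the large-$N$ limit of a matrix diffusion.

## 1. Previous results

Deya and Schott [DS1] solve $dY=f(Y)\,dX\,g(Y)$ in operator norm when $X$ is $\gamma$-Hölder, $\gamma>1/3$, and has a *product Lévy area*. The essential requirement is that
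$$\Big\|\int_s^t (X_u-X_s)\,U\,dX_u\Big\|\le C|t-s|^{2\gamma}\|U\| \tag{1}$$
for every $U$ in the algebra of the past at time $s$. They proved (1) for free Brownian motion [DS1] and for $q$-Brownian motion with $q\ge0$ [DS2].

For non-commutative fractional Brownian motion (fBm) with $1/3<H<1/2$, they constructed $\int P(X)\,dX\,Q(X)$ for polynomials $P,Q$ [DS3]. They also showed that the approximate Lévy areas diverge for $H\le1/4$. They obtained no differential equations in the rough case and expressed "serious doubts" about (1). They left open the range $1/4<H\le1/3$, the case $q\neq0$, a general covariance criterion, and what can be done below $1/4$. Skorohod integrals for $H>1/4$ were later constructed in [DS4].

Chandra, Hairer and Peev [CHP] developed regularity structures for $q$-Gaussian noises. They control operator insertions by replacing the operator norm with a stronger norm. Their rough differential equations require analytic coefficients and are solved locally in time.

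For matrices, Deya [De] proved convergence of the moments of polynomial integrals when $H\ge1/2$. Strong convergence is known for the linear Brownian equations on the unitary group [CDK] and the general linear group [BCC].

We prove (1) and its third-order analogue. We then solve equations with smooth coefficients in operator norm, globally for bounded or linear coefficients, and prove strong convergence of the matrix solutions. To our knowledge, the last result is new for nonlinear multiplicative noise even when $H=1/2$.

## 2. Setting and results

### The noise

We work on $[0,1]$; other horizons follow by rescaling. Let $\mathcal H$ be a separable real Hilbert space with increasing closed subspaces $\mathcal H_t$ and orthogonal projections $P_t$ onto them. Let $x^1,\dots,x^d$ be paths with $x_0^j=0$ and $x^j_t\in\mathcal H_t$, spanning mutually orthogonal subspaces.

**Assumption (A).** There are $H\in(1/4,1/2]$ and $M$ such that, with $\rho=1/(2H)$, the following hold for all $j$ and $s<t$.

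- **(A1)** For all partitions $(u_a),(v_b)$ of $[s,t]$,
$$\Big(\sum_{a,b}|\langle x^j_{u_{a+1}}-x^j_{u_a},x^j_{v_{b+1}}-x^j_{v_b}\rangle|^\rho\Big)^{1/\rho}\le M|t-s|^{2H}.$$
- **(A2)** The path $P_sx^j$ is $C^2$ on $(s,1]$, and $\|\partial_t^iP_sx^j_t\|\le M(t-s)^{H-i}$ for $i=1,2$.

For fBm, take $\mathcal H=L^2(\mathbb R;\mathbb R^d)$, $\mathcal H_t=L^2((-\infty,t];\mathbb R^d)$ and
$$x^j_t=c_H\big[(t-\cdot)_+^{H-1/2}-(-\cdot)_+^{H-1/2}\big]e_j. \tag{2}$$
Condition (A1) is [FV, Prop. 15.5]. Condition (A2) follows, for every Hurst index, by differentiating the kernel. An fBm of index greater than $1/2$ satisfies (A) with $H=1/2$.

We realise the noise through a linear map $\xi$ on $\mathcal H$, in two ways.

**The $q$-model**, $-1<q<1$. The $\xi(h)$ are $q$-Gaussian variables in a C\*-algebra with faithful trace $\tau$ [BKS]. Thus
$$\tau(\xi(h_1)\cdots\xi(h_r))=\sum_{\text{pairings }\pi}q^{\mathrm{cr}(\pi)}\prod_{\{i,j\}\in\pi}\langle h_i,h_j\rangle,$$
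where $\mathrm{cr}$ counts crossings. If $q=0$, we allow an additional unital C\*-algebra $\mathcal B$ free from the noise; otherwise $\mathcal B=\mathbb C$. Put $\mathcal A_t=C^*(\mathcal B,\xi(\mathcal H_t))$. An element is *adapted at $t$* if it lies in $\mathcal A_t$.

**The $N$-model.** The $\xi(h)$ are jointly Gaussian centred Hermitian matrices with
$$\mathbb E\,\xi(h)_{ab}\,\xi(g)_{cd}=N^{-1}\delta_{ad}\delta_{bc}\langle h,g\rangle.$$
Here $\mathcal A_t=M_N(\mathbb C)$, and *adapted at $t$* means measurable for $\mathcal F_t=\sigma(\xi(\mathcal H_t))$. We write $\operatorname{tr}=N^{-1}\operatorname{Tr}$.

In both models $\|\cdot\|$ is the operator norm, maximised over the components of a tuple. Set
$$X_t=(t1,\xi(x^1_t),\dots,\xi(x^d_t)).$$
Let $x^n$ and $X^n$ be the linear interpolations on $D_n=2^{-n}\mathbb Z\cap[0,1]$.

### The equations

We study
$$dY_t=V(Y_t)[dX_t] \tag{3}$$
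for a self-adjoint $\ell$-tuple $Y$. Each component of $V(y)[h]$ is a finite sum of terms
$$F(y)h^jG(y)+G(y)^*h^jF(y)^*,\qquad 0\le j\le d,$$
where $F,G$ are products of factors $f(y^i)$ with $f\in C^\infty(\mathbb R;\mathbb C)$. The index $j=0$ gives a drift. Non-self-adjoint unknowns are covered by taking real and imaginary parts.

We call $V$ *bounded* if every $f$ is the Fourier transform of a complex measure with finite absolute moments of all orders. This includes constants, resolvents and Schwartz functions.

For a unital C\*-algebra $\mathcal A$, consider the $k$-linear maps
$$(h_1,\dots,h_k)\mapsto U_0h_{\nu(1)}^{j_1}U_1\cdots h_{\nu(k)}^{j_k}U_k,$$
placed in the $i$th component of $\mathcal A^\ell$, where $\nu$ is a permutation. Let $\mathcal T_k(\mathcal A)$ be the $\ell^1$-sum, over $(i,\nu,j_1,\dots,j_k)$, of copies of the projective tensor power $\mathcal A^{\hat\otimes(k+1)}$. By linear extension in $U_0\otimes\dots\otimes U_k$, each $\Theta\in\mathcal T_k(\mathcal A)$ defines a $k$-linear map (compare [BG]). A tensor adapted at $s$ is always normed in $\mathcal T_k(\mathcal A_s)$.

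For a piecewise $C^1$ path $Z$, put
$$\mathbf Z_{st}\langle\Theta\rangle=\int_{s<u_1<\dots<u_k<t}\Theta[\dot Z_{u_1},\dots,\dot Z_{u_k}]\,du .$$
Define $V_1=V$ and
$$V_{k+1}(y)[h_1,\dots,h_{k+1}]=\big(DV_k(y)\cdot V(y)[h_1]\big)[h_2,\dots,h_{k+1}].$$
These maps are represented by elements of $\mathcal T_k$ (Lemma 5, after a cutoff if $V$ is not bounded). Let $Y^n$ denote the solution of the ordinary equation $\dot Y^n=V(Y^n)[\dot X^n]$ started at $Y_0$.

### Results

In Theorems A and B we assume (A) and fix $0<\beta<2H-\frac12$.

**Theorem A (well-posedness).** *Consider the $q$-model, with $Y_0$ adapted at $0$.*

1. *For $k\le3$, $s<t$ and $\Theta\in\mathcal T_k(\mathcal A_s)$, the norm limit $\mathbf X_{st}\langle\Theta\rangle=\lim_n\mathbf X^n_{st}\langle\Theta\rangle$ exists, and*
$$\|\mathbf X_{st}\langle\Theta\rangle\|\le C|t-s|^{kH}\|\Theta\|.$$
*In particular, (1) holds with $\gamma=H$.*

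2. *Call a continuous adapted path $Y$ a solution of (3) if, for some $C$ and $\theta>1$ and all $s<t$,*
$$\Big\|Y_t-Y_s-\sum_{k=1}^3\mathbf X_{st}\langle V_k(Y_s)\rangle\Big\|\le C|t-s|^\theta. \tag{4}$$
*If $V$ is bounded, there is a unique solution on $[0,1]$. It is Lipschitz in $Y_0$, and $\sup_t\|Y_t-Y^n_t\|\le C2^{-n\beta}$.*

3. *For general $V$ there is a unique maximal solution. It exists on $[0,1]$ unless its norm is unbounded. If $V(y)$ is linear in $y$, it exists on $[0,1]$.*

Integrals $\int F(Y)\,dX\,G(Y)$ are obtained by adjoining equations. The Lévy area is one of them, so the threshold $1/4$ is optimal by [DS3, Prop. 2.11].

In the $N$-model, let $Y^N$ be the classical finite-dimensional rough path solution of (3), and let $Y^{N,n}$ be the solution driven by $X^n$. For Brownian noise, $Y^N$ is the Stratonovich solution. *Strong convergence* of tuples means convergence of the traces and of the operator norms of all non-commutative polynomials in them.

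**Theorem B (large-$N$ limit).** *Let the initial data $Y_0^N$ be deterministic.*

1. *If $V$ is bounded, then for every $a>0$ there is $C$, independent of $N$, $n$ and $Y_0^N$, such that*
$$\mathbb P\Big(\sup_t\|Y^N_t-Y^{N,n}_t\|>C2^{-n\beta}\Big)\le e^{-aN}.$$

2. *Let $V$ be general. Suppose that $Y^N_0$ converges strongly to $Y_0\in\mathcal B^\ell$ and that the solution $Y$ for $q=0$ exists on $[0,1]$. Then almost surely $Y^N$ exists on $[0,1]$ for all large $N$, and for every polynomial $Q$,*
$$\operatorname{tr}Q(Y^N_{t_1},\dots,Y^N_{t_r})\to\tau\, Q(Y_{t_1},\dots,Y_{t_r}),\qquad \|Q(Y^N_{t_1},\dots,Y^N_{t_r})\|\to\|Q(Y_{t_1},\dots,Y_{t_r})\|,$$
*uniformly in $t_1,\dots,t_r$.*

In particular, the spectrum of each component of $Y^N_t$ converges in Hausdorff distance.

Now let $x$ be given by (2) for $t\in\mathbb R$, with $0<H<1/4$. Fix a smooth $\psi$ supported in $[0,1]$ with integral $1$, put $\psi_\varepsilon=\varepsilon^{-1}\psi(\cdot/\varepsilon)$, and set
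$$x^\varepsilon=\varepsilon^{1/4-H}\,\psi_\varepsilon*x,\qquad 0<\varepsilon\le1.$$
Let $V$ be bounded and without drift, and let $Y_0\in\mathbb R^\ell$ be scalar. Write $Y^\varepsilon$ and $Y^{N,\varepsilon}$ for the solutions driven by $X^\varepsilon=\xi(x^\varepsilon)$ in the two models.

Hairer [Ha] proved that, for fixed $N$, the process $Y^{N,\varepsilon}$ converges in law to the diffusion
$$d\hat Y^N=\sigma\sum_{a<b}[\mathsf V_a,\mathsf V_b](\hat Y^N)\circ dW_{ab},\qquad \mathsf V_a(y)=N^{-1/2}V(y)[E_a]. \tag{5}$$
Here $(E_a)$ is a Hilbert–Schmidt orthonormal basis of Hermitian $d$-tuples, the $W_{ab}$ are independent Brownian motions, and $\sigma=\sigma(H,\psi)>0$.

**Theorem C (below the threshold).**

1. *For each $q$, we have $\sup_{\varepsilon,t}\|Y^\varepsilon_t\|<\infty$, and the limit $L_q(Q)=\lim_{\varepsilon\to0}\tau\,Q(Y^\varepsilon_{t_1},\dots,Y^\varepsilon_{t_r})$ exists for all polynomials $Q$ and all times.*
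2. *As $N\to\infty$, $\operatorname{tr}Q(\hat Y^N_{t_1},\dots,\hat Y^N_{t_r})\to L_0(Q)$ in probability.*
3. *For $q=0$ and $d=1$, the solution of $dU=iU\,dX^\varepsilon$, $U_0=1$, converges in $*$-distribution to free unitary Brownian motion run at speed $\sigma^2$.*

Theorem C does not assert strong convergence, and we do not treat the logarithmic rescaling needed at $H=1/4$. Section 8 shows that (A2) cannot be dropped from Theorem A(1).

**Method.** We split the noise after time $s$ into a smooth predictable part and an independent innovation, as is done for classical fBm in [HL]. We bound the innovation by comparing moments pairing by pairing, in the spirit of Buchholz [Bu]. We then arrange Davie's discrete argument [Da] so that it uses only boundedly many adapted tensors on each dyadic interval. A union bound over these tensors gives constants independent of $N$.

## 3. Gaussian polynomials with operator insertions

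In the $q$-model, put $\phi=\tau$ and $\|\cdot\|_{(p)}=\|\cdot\|$. In the $N$-model, fix an integer $a\ge1$ and put
$$p=2aN,\qquad\phi=\mathbb E\operatorname{tr},\qquad\|\cdot\|_{(p)}=(\mathbb E\|\cdot\|^p)^{1/p}.$$
Constants may depend on $q$ or $a$, but never on $N$. For a normalised GUE matrix $G$ we use the standard bound
$$(\mathbb E\|G\|^u)^{1/u}\le C(1+\sqrt{u/N}),\qquad u\ge1. \tag{6}$$

In this section $s$ is fixed and $\mathcal K=\mathcal H_s^\perp$. The insertions $U_i$ belong to $\mathcal A_s$, and are deterministic in the $N$-model.

**Lemma 1.** *For $h_1,\dots,h_{2r}\in\mathcal K$,*
$$\phi\big(\xi(h_1)U_1\cdots\xi(h_{2r})U_{2r}\big)=\sum_{\pi}w_\pi\prod_{\{i,j\}\in\pi}\langle h_i,h_j\rangle,\qquad \sum_\pi|w_\pi|\le\mu_{2r}\prod_i\|U_i\|,$$
*where the weights $w_\pi$ do not depend on the $h_i$. Here $\mu_{2r}$ is the $2r$th moment of a standard $|q|$-Gaussian in the $q$-model, and $\mathbb E\operatorname{tr}G^{2r}$ in the $N$-model.*

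*Proof.* In the $N$-model, Wick's formula expresses $w_\pi$ as $N^{-r-1}$ times a product of traces of words in the $U_i$, with each $U_i$ occurring once. Thus $|w_\pi|$ is at most $\prod\|U_i\|$ times its value at $U_i=1$. Those values sum to $\mu_{2r}$.

If $q=0$, then $\xi(\mathcal K)$ is free from $\mathcal A_s$. By [NS, Thm 14.4], $w_\pi$ vanishes for crossing $\pi$, and is otherwise a product of traces $\tau$ of such words. The bound follows.

Let $q\ne0$. By density, assume that the $U_b$ are polynomials in $\xi(\mathcal H_s)$. A contributing pairing consists of a pairing $\pi$ of the $h_i$ and a pairing of the letters in the $U_b$. A chord from $U_b$ to $U_{b'}$ crosses $\{i<j\}\in\pi$ exactly when just one of $b,b'$ lies in $[i,j)$.

Choose unit vectors $v^0,v^1\in\mathbb R^2$ with $\langle v^0,v^1\rangle=q$, and set
$$v_b=\bigotimes_{\{i<j\}\in\pi}v^{\mathbf 1[i\le b<j]}.$$
Then $\langle v_b,v_{b'}\rangle$ is $q$ raised to the number of those crossings. Therefore
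$$w_\pi=q^{\mathrm{cr}(\pi)}\,\tau\big(\iota_1(U_1)\cdots\iota_{2r}(U_{2r})\big),$$
where $\iota_b$ sends $\xi(f)$ to $\xi(f\otimes v_b)$ in a larger $q$-Gaussian algebra. Each $\iota_b$ preserves moments, so it is isometric by faithfulness of the traces. Hence $|w_\pi|\le|q|^{\mathrm{cr}(\pi)}\prod\|U_b\|$. ∎

Let $B^1,B^2,\dots$ be independent classical isonormal processes on $\mathcal H$. For $c$ in the $k$th projective tensor power of $\mathcal H$, define
$$\|c\|_*=\max_{\chi\in\mathbb N^k}\big\|(B^{\chi_1}\otimes\dots\otimes B^{\chi_k})(c)\big\|_{L^2}.$$
This norm is invariant under permutations of the factors. Equivalence of moments in a fixed Wiener chaos gives $\|c\otimes c'\|_*\le C\|c\|_*\|c'\|_*$.

Moreover, if $c'$ is obtained from $c$ by contracting some disjoint pairs of indices, its Hilbert tensor norm satisfies
$$\|c'\|_2\le\|c\|_*. \tag{7}$$
To see this, give each contracted pair its own process $B^i$, and each remaining index its own process. Conditioning on the latter processes produces a variable of $L^2$ norm $\|c'\|_2$.

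Write $\xi(c)\langle U\rangle$ for the linear extension in $c$ of $U_0\xi(h_1)U_1\cdots\xi(h_k)U_k$.

**Lemma 2.** *For $c\in\mathcal K^{\hat\otimes k}$, we have $\|\xi(c)\langle U\rangle\|_{(p)}\le C_k\|c\|_*\prod_i\|U_i\|$.*

*Proof.* We may assume that $c$ is a finite sum of elementary tensors, that $U_0=U_k=1$, and that $\|U_i\|\le1$. Put $\Xi=\xi(c)\langle U\rangle$. Lemma 1 gives
$$\phi((\Xi\Xi^*)^r)=\sum_\pi w_\pi c^{[\pi]},$$
where $c^{[\pi]}$ is the complete contraction along $\pi$ of $2r$ copies of $c$, with alternate copies reversed.

First contract the pairs internal to each copy. By (7), this leaves $2r$ tensors of Hilbert norm at most $\|c\|_*$. Next merge two tensors by contracting all their common indices. By Cauchy–Schwarz, the norm of the result is at most the product of the two norms, and no internal pair is created. Repeating this gives $|c^{[\pi]}|\le\|c\|_*^{2r}$. Hence
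$$\phi((\Xi\Xi^*)^r)\le\|c\|_*^{2r}\mu_{2rk}.$$
In the $q$-model, a standard $|q|$-Gaussian has norm $2/\sqrt{1-|q|}$, and we let $r\to\infty$. In the $N$-model, take $2r=p$. Then $\mathbb E\|\Xi\|^p\le N\|c\|_*^p\,\mathbb E\|G\|^{pk}$, and we conclude by (6) and $N^{1/p}\le2$. ∎

## 4. Iterated integrals

Fix $m\ge1$ and $0\le\beta<\eta\le1/2$. For a smooth or piecewise linear path $z$ in $\mathcal H^d$, let
$$S^k_{st}(z)=\int_{s<u_1<\dots<u_k<t}\dot z_{u_1}\otimes\dots\otimes\dot z_{u_k}\,du.$$
Norms of $S^k_{st}(z)$ are maximised over components. Call $z$ *regular* if, for all $s<t$ and $k\le m$,
$$\|S^k_{st}(z)\|_*\le C|t-s|^{k\eta},\qquad\|P_s\dot z_t\|\le C|t-s|^{\eta-1}.$$
Call two regular paths $z,\tilde z$ *$\delta$-close* if
$$\|S^k_{st}(z)-S^k_{st}(\tilde z)\|_*\le\delta|t-s|^{k\eta-\beta},\qquad\|P_s(\dot z_t-\dot{\tilde z}_t)\|\le\delta|t-s|^{\eta-\beta-1}.$$
Write $Z_t=(t1,\xi(z_t))$, and similarly $\tilde Z$.

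**Proposition 3.** *Let $z,\tilde z$ be regular and $\delta$-close. In either model, if $k\le m$ and $\Theta\in\mathcal T_k$ is adapted at $s$ with $\|\Theta\|\le1$, then*
$$\|\mathbf Z_{st}\langle\Theta\rangle\|_{(p)}\le C|t-s|^{k\eta},\qquad\|(\mathbf Z_{st}-\tilde{\mathbf Z}_{st})\langle\Theta\rangle\|_{(p)}\le C\delta|t-s|^{k\eta-\beta}.$$

*Proof.* For any two paths $e,b$, sorting by the positions occupied by $\dot b$ gives
$$S^k_{s't'}(e+b)=\sum_{r+k_0+\dots+k_r=k}\ \int_{s'<u_1<\dots<u_r<t'}S^{k_0}_{s'u_1}(e)\otimes\dot b_{u_1}\otimes\dots\otimes\dot b_{u_r}\otimes S^{k_r}_{u_rt'}(e)\,du. \tag{8}$$
Put $\Delta=t-s$, $v=P_sz$ and $w=z-v$. Then $\int_s^t\|\dot v\|\le C\Delta^\eta$. Applying (8) with $e=z$ and $b=-v$ gives
$$\|S^k_{s't'}(w)\|_*\le C\Delta^{k\eta}\qquad\text{for }[s',t']\subset[s,t].$$

Now apply (8) to $Z=e+b$, with $e_u=(0,\xi(w_u))$ and $b_u=(u1,\xi(v_u))$. The entire path $b$ is adapted at $s$, whereas $w$ takes values in $\mathcal H_s^\perp$. In the $N$-model, condition on $\mathcal F_s$. This freezes $\Theta$ and $b$ and leaves the law of $e$ unchanged.

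By the definition of the projective norm, it suffices to treat an elementary tensor $\Theta$. Each integrand then has the form $\xi(c)\langle U'\rangle$. Here $c$ is a permuted tensor product of components of the $S^{k_i}(w)$, and the $U'_i$ are products of factors of $\Theta$ and components of the $\dot b_{u_i}$. Lemma 2 bounds the conditional norm of $\mathbf Z_{st}\langle\Theta\rangle$ by
$$C\sum_{r=0}^k\Delta^{(k-r)\eta}\Lambda^r,\qquad\Lambda=\int_s^t\|\dot b_u\|\,du.$$
Minkowski's inequality and $\|\xi(h)\|_{(kp)}\le C\|h\|$ give $\|\Lambda\|_{(kp)}\le C\Delta^\eta$. This proves the first bound.

For the second, subtract the expansions for $z$ and $\tilde z$ in both applications of (8), and telescope each product. Every term contains exactly one difference. Since $\int_s^t\|\dot v-\dot{\tilde v}\|\le C\delta\Delta^{\eta-\beta}$, each of the preceding bounds acquires the factor $C\delta\Delta^{-\beta}$. ∎

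**Lemma 4.** *Assume (A), and take $m=3$, $\eta=H$ and $0<\beta<2H-\frac12$. The paths $x^n$ are regular, uniformly in $n$. For $n'\ge n$, the paths $x^n$ and $x^{n'}$ are $C2^{-n\beta}$-close.*

*Proof.* We use the following classical result [FV, Thm 15.33], [FR, Thm 1]. Let $B$ be a continuous centred Gaussian process on $[0,1]$ with independent components, whose covariance has $\rho$-variation at most $K$, where $\rho<2$. Its canonical iterated integrals of order at most $3$ are bounded in $L^2$. For any $0<\gamma<2-\rho$, those of a uniform piecewise linear interpolation $B'$ differ from them in $L^2$ by at most
$$C\sup_u\|B_u-B'_u\|_{L^2}^{\gamma}.$$
Both bounds hold on all subintervals, with constants depending only on $K,\rho,\gamma$ and the dimension.

Put $h=2^{-n}$. If $t-s\ge h$, enlarge $[s,t]$ to an interval with endpoints in $D_n$ and length at most $3(t-s)$. Rescale the process $(B^i(x^j))_{i\le3,\,j\le d}$ from that interval to $[0,1]$, and apply the result with $\gamma=\beta/H<2-\rho$. We obtain
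$$\|S^k_{st}(x^n)\|_*\le C|t-s|^{kH},\qquad \|S^k_{st}(x^n)-S^k_{st}(x^{n'})\|_*\le Ch^\beta|t-s|^{kH-\beta}.$$
If $t-s<h$, the first bound follows from $\|\dot x^n\|\le Ch^{H-1}$. The second then follows from the first, for $n$ and $n'$, by the triangle inequality.

The same two observations give the bounds on $P_s\dot x^n_t$ when $t-s\le2h$. When $t-s>2h$, the vector $P_s\dot x^n_t$ is the average of $\partial_uP_sx_u$ over a cell on which $u-s\ge(t-s)/2$. By (A2), it has norm at most $C(t-s)^{H-1}$ and lies within $Ch(t-s)^{H-2}$ of $\partial_tP_sx_t$. The same holds for $n'$, which proves closeness. ∎

**Proof of Theorem A(1).** Proposition 3 and Lemma 4 show that $\mathbf X^n_{st}$ is Cauchy and give the stated bound. They also give
$$\|(\mathbf X_{st}-\mathbf X^n_{st})\langle\Theta\rangle\|\le C2^{-n\beta}|t-s|^{kH-\beta}\|\Theta\|. \tag{9}$$
∎

## 5. Dimension-free stability

Throughout this section $V$ is bounded.

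**Lemma 5.** *The $V_k$ are represented by smooth maps $V_k:\mathcal A_{\rm sa}^\ell\to\mathcal T_k(\mathcal A)$ that commute with unital $*$-homomorphisms. These maps and all their derivatives are bounded, independently of $\mathcal A$.*

*Proof.* Consider finite sums of maps
$$y\mapsto\int F_0(\lambda,y)\otimes\dots\otimes F_k(\lambda,y)\,\mu(d\lambda). \tag{10}$$
Here each $F_j$ is a product of unitaries $e^{i\lambda_by^{i_b}}$, and $\mu$ is a complex measure on some $\mathbb R^r$ with all absolute moments finite. The map $V_1$ has this form. Duhamel's formula reads
$$De^{i\lambda y}\cdot h=i\lambda\int_0^1e^{iu\lambda y}\,h\,e^{i(1-u)\lambda y}\,du.$$
It bounds the $j$th derivative of $e^{i\lambda y}$ by $|\lambda|^j$, so maps of the form (10) have the asserted properties. It also shows that $V_{k+1}$ has this form whenever $V_k$ does. ∎

Let $\Phi_{st}$ be the flow of $\dot Y=V(Y)[\dot Z]$. Iterating the fundamental theorem of calculus gives
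$$\Big\|\Phi_{st}(y)-y-\sum_{k=1}^m\mathbf Z_{st}\langle V_k(y)\rangle\Big\|\le C\Big(\int_s^t\|\dot Z\|\Big)^{m+1}. \tag{11}$$
For $s<u<t$, put $A^i=\mathbf Z_{su}\langle V_i(y)\rangle$. Let $T_k(y,A)$ be the Taylor polynomial of degree $m-k$ at $0$ of
$$\lambda\mapsto V_k\Big(y+\sum_{i=1}^m\lambda^iA^i\Big),$$
evaluated at $\lambda=1$. Then
$$\sum_{k=1}^m\mathbf Z_{st}\langle V_k(y)\rangle=\sum_{k=1}^mA^k+\sum_{k=1}^m\mathbf Z_{ut}\langle T_k(y,A)\rangle. \tag{12}$$
To prove (12), replace $Z$ by $\lambda Z$ in $\Phi_{st}=\Phi_{ut}\circ\Phi_{su}$. Expand both sides by (11), and add the coefficients of $\lambda,\dots,\lambda^m$.

Fix exponents with
$$\frac1{m+1}<\alpha<\eta,\qquad\theta=(m+1)\alpha,\qquad0\le\beta<\min(\alpha,\theta-1). \tag{13}$$
In the $N$-model, a bound holds *with overwhelming probability* (w.o.p.) if, for every $a$, it holds outside an event of probability at most $e^{-aN}$. Its constant may depend on $a$, but not on $N$ or the mesh. In the $q$-model, "w.o.p." means that the bound holds, with a constant independent of the mesh.

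Let $\mathcal I_n$ be the set of dyadic intervals of length at least $2^{-n}$. Those of length $2^{-n}$ are called *cells*. For a sequence $(Y_t)_{t\in D_n}$ and $I=[s,t]$, define
$$A^k_I=\mathbf Z_{st}\langle V_k(Y_s)\rangle,\qquad R_I=Y_t-Y_s-\sum_{k=1}^mA^k_I .$$
Define $\tilde A,\tilde R$ in the same way from $\tilde Y,\tilde Z$.

**Proposition 6.** *Let $z,\tilde z$ be regular and $\delta$-close, and suppose that their restrictions to $[0,t]$ lie in $\mathcal H_t^d$ for every $t\in D_n$. Let $Y,\tilde Y$ be adapted self-adjoint sequences such that, w.o.p., $\|R_J\|+\|\tilde R_J\|\le C|J|^\theta$ for all cells $J$. Then, w.o.p.:*

*(a) For all $I\in\mathcal I_n$, $\|R_I\|\le C|I|^\theta$, and the oscillation of $Y$ on $I\cap D_n$ is at most $C|I|^\alpha$.*

*(b) $\displaystyle\max_{t\in D_n}\|Y_t-\tilde Y_t\|\le C\big(\|Y_0-\tilde Y_0\|+\delta+2^{-n(\theta-1)}\big)$.*

*Proof.* If $I=[s,t]\in\mathcal I_n$ is not a cell, let $I^-=[s,u]$ and $I^+=[u,t]$ be its halves. Put
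$$\Theta^k_I=V_k(Y_u)-T_k(Y_s,A_{I^-}).$$
This tensor is adapted at $u$, and (12) gives
$$R_I=R_{I^-}+R_{I^+}+\sum_k\mathbf Z_{I^+}\langle\Theta^k_I\rangle. \tag{14}$$

*Step 1: the good event.* To each $J\in\mathcal I_n$, with left endpoint $v$, attach the tensors $V_k(Y_v)$, $V_k(\tilde Y_v)$ and their difference, for $k\le m$. If $J=I^+$, also attach $\Theta^k_I$, $\tilde\Theta^k_I$ and their difference. These are at most $6m$ tensors, all adapted at $v$.

We claim that, w.o.p., every attached tensor $\Theta$ of order $k$ satisfies
$$\|\mathbf Z_J\langle\Theta\rangle\|,\ \|\tilde{\mathbf Z}_J\langle\Theta\rangle\|\le K|J|^{k\alpha}\|\Theta\|,\qquad\|(\mathbf Z_J-\tilde{\mathbf Z}_J)\langle\Theta\rangle\|\le K\delta|J|^{k\alpha-\beta}\|\Theta\|. \tag{15}$$
In the $q$-model this is Proposition 3. In the $N$-model, apply that proposition to $\Theta/\|\Theta\|$ and use Markov's inequality. We may assume $a\ge1/(\eta-\alpha)$. The total probability of failure is at most
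$$18m\,(C/K)^p\sum_{j\ge0}2^j2^{-jp(\eta-\alpha)}\le36m\,(C/K)^p.$$
This is at most $e^{-aN}$ for a sufficiently large $K$ independent of $N$ and $n$. The rest of the proof is deterministic.

*Step 2: an iteration rule.* Suppose that nonnegative numbers satisfy
$$r_I\le(1+C|I|^\alpha)(r_{I^-}+r_{I^+})+e_I.$$
Since $\prod_j(1+C2^{-j\alpha})<\infty$, iteration down the dyadic tree gives
$$r_I\le C\Big(\sum_{\text{cells }J\subset I}r_J+\sum_{I'\subset I}e_{I'}\Big). \tag{16}$$
Also, $\sum_{I'\subset I}|I'|^\gamma\le C|I|^\gamma$ whenever $\gamma>1$.

*Step 3: proof of (a).* Put $\kappa=|I|^\alpha$ and $b^i=\kappa^{-i}A^i_{I^-}$. By (15), $\|b^i\|\le C$. Write
$$\Theta^k_I=\big[V_k(Y_u)-V_k(Y_u-R_{I^-})\big]+\Big[V_k\Big(Y_s+\sum_i\kappa^ib^i\Big)-T_k(Y_s,A_{I^-})\Big]. \tag{17}$$
The second bracket is a Taylor remainder in $\kappa$. By Lemma 5 it equals $\kappa^{m+1-k}$ times a function of $(Y_s,b)$ that is bounded and Lipschitz, uniformly for bounded $b$ and $\kappa\le1$. Hence
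$$\|\Theta^k_I\|\le C\big(\|R_{I^-}\|+|I|^{(m+1-k)\alpha}\big).$$
By (14) and (15), Step 2 applies to $r_I=\|R_I\|$ with $e_I=C|I|^\theta$. This gives $\|R_I\|\le C|I|^\theta$, and therefore $\|Y_t-Y_s\|\le C|I|^\alpha$.

Every point of $I\cap D_n$ can be reached from $s$ by dyadic subintervals of distinct lengths. Summing over them proves the oscillation bound. The same bounds hold for $\tilde Y$.

*Step 4: proof of (b).* Put $E=Y-\tilde Y$ and
$$d_I=\max_{I\cap D_n}\|E\|,\qquad g_I=d_I+\delta|I|^{-\beta}.$$
By (15), $\|A^k_I-\tilde A^k_I\|\le C|I|^{k\alpha}g_I$. In particular, $\|b-\tilde b\|\le Cg_I$ in (17).

The first brackets in (17) for $Y$ and $\tilde Y$ differ by at most $C\|R_{I^-}-\tilde R_{I^-}\|+C\|R_{I^-}\|d_I$. Using (a), we obtain
$$\|\Theta^k_I-\tilde\Theta^k_I\|\le C\big(\|R_{I^-}-\tilde R_{I^-}\|+|I|^{(m+1-k)\alpha}g_I\big).$$
Subtract the two versions of (14), writing each difference as $\mathbf Z\langle\Theta-\tilde\Theta\rangle+(\mathbf Z-\tilde{\mathbf Z})\langle\tilde\Theta\rangle$. Step 2 then applies to $r_I=\|R_I-\tilde R_I\|$ with $e_I=C|I|^\theta g_I$. Since $\theta-\beta>1$,
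$$\|R_I-\tilde R_I\|\le C\big(|I|^\theta g_I+|I|2^{-n(\theta-1)}\big).$$
With $\delta'=\delta+2^{-n(\theta-1)}$, it follows that
$$\|E_t-E_s\|\le C\big(|I|^\alpha d_I+|I|^{\alpha-\beta}\delta'\big).$$
Summing over subintervals as in Step 3 gives
$$d_I\le\|E_s\|+C_1(|I|^\alpha d_I+\delta').$$
Choose $j_0$ with $C_12^{-j_0\alpha}\le1/2$. If $n\ge j_0$, then $d_I\le2\|E_s\|+2C_1\delta'$ on each of the $2^{j_0}$ intervals of length $2^{-j_0}$. Applying this successively proves (b). If $n<j_0$, then $\delta'$ is bounded below, and (b) follows from (a). ∎

**Remark 7.** Suppose in addition that $\sup\|\dot z\|\le C2^{n(1-\eta)}$. Then $\big\|\int_J\|\dot Z\|\big\|_{(p)}\le C|J|^\eta$ for each cell $J$. The union bound of Step 1 gives $\int_J\|\dot Z\|\le C|J|^\alpha$ for all cells, w.o.p. By (11), the solution of the ordinary equation driven by $Z$ therefore satisfies the hypothesis of Proposition 6. Its oscillation bound holds on the whole of each $I\in\mathcal I_n$.

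## 6. Proofs of Theorems A and B

Take $m=3$ and $\eta=H$. Since $\beta<2H-\frac12\le\min(H,4H-1)$, we can choose $\alpha$ satisfying (13).

**Convergence of the approximations.** Let $V$ be bounded and $n'\ge n$. By Lemma 4 and Remark 7, Proposition 6(a) applies to $Y^{n'}$ on $D_{n'}$. In particular, it bounds the remainders of $Y^{n'}$ on intervals of length $2^{-n}$. We may therefore apply Proposition 6(b) on $D_n$ to $Y^n$ and $Y^{n'}$, with $\delta=C2^{-n\beta}$. Adding the oscillation bounds between grid points gives
$$\sup_t\|Y^n_t-Y^{n'}_t\|\le C2^{-n\beta}\qquad\text{w.o.p.}, \tag{18}$$
with $C$ independent of $n$, $n'$ and the initial condition.

**Proof of Theorem B(1).** For fixed $N$, the vector fields are bounded with bounded derivatives. Classical Gaussian rough path theory [FV] shows that $Y^{N,n'}\to Y^N$ uniformly, in probability. Let $n'\to\infty$ in (18). ∎

**Proof of Theorem A(2).** By (18), $Y^n$ converges uniformly, at the stated rate, to a continuous path $Y$. This path is adapted at dyadic times, and hence at all times by continuity from the left.

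In the $q$-model, (15) holds for every interval and every adapted tensor. Step 3 therefore applies to any $[s,t]$ with endpoints in $D_n$, if we repeatedly split at a grid point nearest the midpoint. Each piece has at most $2/3$ of the length of its parent, so Step 2 remains valid. This proves (4) for $(Y^n,\mathbf X^n)$ on $D_n$, uniformly in $n$.

Letting $n\to\infty$ proves (4) for dyadic $s,t$. By (9), the function $(s,t)\mapsto\mathbf X_{st}\langle V_k(Y_s)\rangle$ is a uniform limit of continuous functions. Hence (4) holds for all $s<t$.

By (9), identity (12) passes to $\mathbf X$ for dyadic $s<u<t$ and adapted $y$. The proof of Proposition 6 thus applies with $\mathbf Z=\tilde{\mathbf Z}=\mathbf X$ and $\delta=\beta=0$. Given two solutions, choose $\alpha\in(1/4,H)$ so that $4\alpha$ is at most both of their exponents in (4). Letting $n\to\infty$ in (b) gives
$$\sup_t\|Y_t-\tilde Y_t\|\le C\|Y_0-\tilde Y_0\|.$$
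This proves uniqueness, and the same argument works on $[0,T]$ for dyadic $T$. The constructed solutions satisfy (4) with a common constant, so the Lipschitz constant is uniform. ∎

**Proof of Theorem A(3).** Define $V^R$ by multiplying every $f$ by a compactly supported smooth function equal to $1$ on $[-R,R]$. Then $V^R$ is bounded, and $V^R_k(y)=V_k(y)$ as multilinear maps when $\|y\|<R$. The value $\mathbf X_{st}\langle\Theta\rangle$ depends only on the multilinear map defined by $\Theta$, because this is true of $\mathbf X^n$.

By uniqueness, the solutions for different cutoffs agree until they leave the smaller ball. They define the unique maximal solution. If its norm stays bounded, it agrees with one cutoff solution and extends to $[0,1]$.

If $V$ is linear, use instead the cutoff $y\mapsto RV^1(y/R)$. Its solution is $R$ times the solution for $V^1$ started at $Y_0/R$. Since $0$ is a solution for $V^1$, Lipschitz dependence bounds this path by $C\|Y_0\|$, with $C$ independent of $R$. Take $R>C\|Y_0\|$. ∎

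**Proof of Theorem B(2).** We use Male's extension [Ma, Thm 1.6] of the Haagerup–Thorbjørnsen theorem [HT]. It states that finitely many independent GUE matrices, together with a strongly convergent deterministic tuple, almost surely converge strongly to a free semicircular family and a copy of the limiting tuple free from it.

First let $V$ be bounded, and fix $n$. The path $x^n$ lies in the span of finitely many orthonormal vectors $e_1,\dots,e_L$. Almost surely, $(Y_0^N,\xi(e_1),\dots,\xi(e_L))$ converges strongly to its free counterpart. In particular, all these elements have norm at most some $R$ for large $N$.

Solve the equation driven by $X^n$ in the universal unital C\*-algebra $\mathcal U$ generated by $\ell+L$ self-adjoint elements of norm at most $R$. By Lemma 5, the canonical $*$-homomorphisms send this solution to $Y^{N,n}$ and to $Y^n$. These homomorphisms are contractions. Convergence of norms and traces therefore extends from polynomials to all of $\mathcal U$, uniformly on compact sets. This proves the assertion for $Y^{N,n}$ and $Y^n$, uniformly in the times.

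By Theorem B(1) and Borel–Cantelli, almost surely
$$\limsup_N\,\sup_t\|Y^N_t-Y^{N,n}_t\|\le C2^{-n\beta}\qquad\text{for every }n.$$
Theorem A(2) gives the same bound for $Y-Y^n$. Letting $n\to\infty$ proves the result for bounded $V$.

For general $V$, choose $R>\sup_t\|Y_t\|$ and apply the result to $V^R$. Almost surely, for large $N$, the matrix solution for $V^R$ has norm less than $R$ at all times. It then solves the original equation. ∎

## 7. Proof of Theorem C

Besides (5), we use the rough path form of Hairer's theorem [Ha, Thm 1.2 and Section 3]. In every finite dimension, the iterated integrals up to order $4$ of the classical process $\varepsilon^{1/4-H}\psi_\varepsilon*B^H$ converge in law in the $\eta$-Hölder rough path topology, for an $\eta\in(1/5,1/4)$. Take $m=4$, $\beta=0$ and $\alpha\in(1/5,\eta)$.

*Step 1: the paths $x^\varepsilon$ are uniformly regular.* On a sum of Wiener chaoses of bounded order, boundedness in probability implies boundedness of all moments. This follows from equivalence of moments and the Paley–Zygmund inequality. Hairer's theorem therefore gives
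$$\|S^k_{st}(x^\varepsilon)\|_*\le C|t-s|^{k\eta},\qquad k\le4.$$
It also shows that all joint moments of the classical iterated integrals are bounded and converge as $\varepsilon\to0$.

Differentiating the mollifier gives $\|\dot x^\varepsilon_t\|\le C\varepsilon^{-3/4}$. If $t-s>2\varepsilon$, the bound (A2) for the kernel (2) gives
$$\|P_s\dot x^\varepsilon_t\|\le C\varepsilon^{1/4-H}(t-s)^{H-1}.$$
Together these imply $\|P_s\dot x^\varepsilon_t\|\le C(t-s)^{-3/4}\le C(t-s)^{\eta-1}$ for all $s<t$. Finally, $x^\varepsilon$ is adapted because $\psi$ is supported in $[0,1]$.

*Step 2: a uniform Euler approximation.* Let $\bar Y$ be the sequence on $D_n$ with $\bar Y_0=Y_0$ and zero remainder on each cell. Apply Remark 7 and Proposition 6(a) to $Y^\varepsilon$ on a sufficiently fine grid. Then apply Proposition 6(b) on $D_n$ with $\delta=0$. In either model we obtain, w.o.p. and uniformly in $\varepsilon$,
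$$\sup_t\|Y^\varepsilon_t\|\le C,\qquad\sup_t\|Y^\varepsilon_t-\bar Y_{2^{-n}\lfloor2^nt\rfloor}\|\le C2^{-n\min(\alpha,\theta-1)}.$$
From now on take $a=1$.

*Step 3: polynomial approximation.* Define a *signature polynomial* to be a fixed finite linear combination of $1$ and of terms $\xi(c^\varepsilon)\langle1,\dots,1\rangle$. Here $c^\varepsilon$ is a permuted tensor product of components of the $S^k_J(x^\varepsilon)$, with $k\le4$ and $J$ a cell. Signature polynomials form a $*$-algebra. Inserting them into $\mathbf X^\varepsilon_J\langle\cdot\rangle$ again gives signature polynomials.

In (10), restrict $\mu$ to a compact set and truncate the exponential series. This approximates $V_k$ within any $\gamma'>0$, on any given ball and uniformly in $\mathcal A$, by a finite sum $V_k'$ of tensor products of polynomials. On successive cells $[s,t]$, define
$$\Pi_0=Y_0,\qquad\Pi_t=\operatorname{Re}\Big(\Pi_s+\sum_k\mathbf X^\varepsilon_{st}\langle V'_k(\Pi_s)\rangle\Big).$$
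The union bound behind (15) applies to the adapted tensors $V_k(\bar Y_s)-V'_k(\Pi_s)$. As long as $\Pi_s$ stays in the chosen ball, it gives
$$\|\bar Y_t-\Pi_t\|\le C\|\bar Y_s-\Pi_s\|+C\gamma'.$$
Choose the radius to exceed the bound on $\bar Y$ by $1$. For fixed $n$ and small $\gamma'$, induction gives $\max\|\bar Y-\Pi\|\le C_n\gamma'$.

Abbreviate $Q(Y^\varepsilon)=Q(Y^\varepsilon_{t_1},\dots,Y^\varepsilon_{t_r})$. Given $\gamma>0$, choose first $n$ and then $\gamma'$. We obtain a signature polynomial $\Pi$ such that, for each $\varepsilon$,
$$\|Q(Y^\varepsilon)-\Pi^\varepsilon\|\le\gamma. \tag{19}$$
The same $\Pi$ works in the chosen $q$-model and, with probability at least $1-e^{-N}$, in every $N$-model.

*Step 4: the limits.* By Wick's formula, $\tau(\Pi^\varepsilon)$ is a fixed linear combination of complete contractions of the tensors $c^\varepsilon$. Giving each contracted pair its own process $B^i$ identifies such a contraction with a joint moment of classical iterated integrals. By Step 1, $\tau(\Pi^\varepsilon)$ converges. Since $\gamma$ in (19) is arbitrary, assertion (1) follows.

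Now let $q=0$. The GUE genus expansion for one and for two traces involves finitely many such contractions, all bounded in $\varepsilon$. It gives
$$\mathbb E|\operatorname{tr}\Pi^{N,\varepsilon}-\tau(\Pi^\varepsilon)|^2\le C_\Pi N^{-2}.$$
Therefore, uniformly in $\varepsilon$,
$$\mathbb P\big(|\operatorname{tr}Q(Y^{N,\varepsilon})-\tau\,Q(Y^\varepsilon)|>3\gamma\big)\le e^{-N}+C_\Pi(\gamma N)^{-2}.$$
Let $\varepsilon\to0$, using convergence in law to (5), and then let $N\to\infty$. This proves (2).

*Step 5: the unitary equation.* Its solutions remain unitary, so a cutoff makes $V$ bounded without changing them. Here $\mathsf V_a(U)=iUE_a/\sqrt N$, and (5) becomes
$$d\hat U=i\sigma\hat U\circ d\Gamma,\qquad\Gamma=\frac iN\sum_{a<b}[E_a,E_b]W_{ab}.$$
For Hermitian $A$, the identity $\sum_aE_aAE_a=(\operatorname{Tr}A)1$ gives
$$\mathbb E(\operatorname{Tr}A\Gamma_1)^2=\frac1{2N^2}\sum_a\|[A,E_a]\|_{\rm HS}^2=\frac{\operatorname{Tr}A^2}N-\frac{(\operatorname{Tr}A)^2}{N^2}.$$
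Thus, if $w$ is an independent real Brownian motion, $\Gamma+N^{-1}w1$ is a standard Hermitian Brownian motion. Hence $e^{i\sigma w_t/N}\hat U_t$ is unitary Brownian motion at time $\sigma^2t$. By Biane's theorem [Bi], it converges as a process to free unitary Brownian motion at that speed. The scalar factor tends to $1$, so (3) follows from (2). ∎

## 8. The classical covariance criterion is not sufficient

For classical Gaussian rough paths, (A1) suffices. Deya and Schott asked for an analogous criterion in the free setting [DS3, §2.7.2]. Assumption (A) provides one, and some condition beyond (A1) is necessary.

**Proposition D.** *There are a semicircular process $X$ on $[0,3]$ satisfying (A1) with $H=1/2$ and an element $U\in C^*(1,X_u:u\le2)$ such that the sequence $\int_2^3(X^n_u-X^n_2)\,U\,dX^n_u$ is unbounded.*

*Proof.* Let $S$ be a free Brownian motion. Set $X_t=S_t$ for $t\le2$, and $X_{2+t}=S_2+S_{1+t}-S_1$ for $0\le t\le1$. Increments have nonnegative covariances and $\tau((X_t-X_s)^2)\le2|t-s|$. Hence (A1) holds.

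Let $s_1,\dots,s_{2^n}$ be the normalised increments of $S$ on $[1,2]$. The approximate area is
$$\Psi_n(U)=\sum_{i,j}c_{ij}s_iUs_j,\qquad c_{ij}=2^{-n}\big(\mathbf 1_{i<j}+\tfrac12\mathbf 1_{i=j}\big).$$
By Kaplansky's density theorem, we may compute $\|\Psi_n\|$ on the von Neumann algebra of the past.

Take a spectral projection $e$ of $S_1$ with trace $1/L$. It is free from the $s_i$. For self-adjoint $b$ free from $e$, the compression $ebe$ is distributed in the corner algebra as the average of $L$ free copies of $b$ [NS, Lecture 14]. The free law of large numbers in norm, applied to real and imaginary parts, gives
$$\|es_is_je-\delta_{ij}e\|\to0\qquad(L\to\infty).$$
Put $u_{ij}=1/(\pi(j-i))$ for $i\ne j$ and $u_{ii}=0$. Hilbert's inequality gives $\|u\|\le1$. For $U=\sum_{k,l}u_{kl}s_kes_l$, we have, as $L\to\infty$,
$$\|U\|\le\big\|[es_ks_le]_{k,l}\big\|\to1,\qquad\|e\Psi_n(U)e\|\to\sum_{i,j}c_{ij}u_{ij}.$$
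Therefore
$$\|\Psi_n\|\ge\frac{2^{-n}}\pi\sum_{i<j}\frac1{j-i}\longrightarrow\infty.$$
The uniform boundedness principle completes the proof. ∎
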